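\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\cU{\mathcal{U}}
\def\cR{\mathcal{R}}
\def\CUT{\mathrm{CUT}}
\def\MP{\mathrm{MP}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\bc{\mathbf{c}}
\def\bd{\mathbf{d}}
\def\hC{\widehat{C}}
\def\tC{\widetilde{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Fn}[1]{\|#1\|_{\rm F}}

\begin{document}

\title[The inverse Ising problem and the cut polytope]{The inverse Ising problem for orthogonally invariant correlations, and the volume of the cut polytope}
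\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when an orthogonally invariant random matrix is the correlation matrix of a system of Ising spins. For every limiting spectrum there is a sharp threshold in the strength of the correlations. Below it, the maximum entropy converges to the Legendre transform of the free energy of the spin glass with orthogonally invariant couplings. No high-temperature condition is needed. We obtain two explicit results. The cut polytope has asymptotically the same volume radius as its semidefinite relaxation. For $m$ uniformly random observations of $n$ spins, the Ising maximum likelihood estimator begins to exist at $m/n=1$, so the capacity for storing random patterns as ground states is one pattern per spin. The proof shows that adapting the couplings to the individual entries of the target gains nothing over adapting them to its spectrum. It rests on an operator norm bound for Lipschitz functions of a Gaussian matrix that commute with signed permutations.
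\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a symmetric $n\times n$ matrix with unit diagonal. We ask whether some law $\pi$ on $\{\pm1\}^n$ has $\E_\pi[\sigma\sigma^\top]=C$, and how large its Shannon entropy $H(\pi)$ can be. The matrices for which $\pi$ exists form the cut polytope
\[\CUT_n=\mathrm{conv}\{\sigma\sigma^\top:\sigma\in\{\pm1\}^n\}.\]
We regard it as a convex body in the $\binom n2$-dimensional space of off-diagonal entries. The maximum entropy is
\begin{equation}\label{eq:dual}
S_n(C)=\inf_{J=J^\top}\Big\{\Phi(J)-\frac12\Tr JC\Big\},\qquad
\Phi(J)=\log\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\frac12\sigma^\top J\sigma\Big).
\end{equation}
The function $S_n$ is concave, lies in $[0,n\log2]$ on $\CUT_n$, and equals $-\infty$ elsewhere. The infimum is attained exactly when $C$ is an interior point, and a minimizer is then the couplings matrix of an Ising model with correlations $C$ \cite[Chapter 3]{WJ}. This is the inverse Ising problem. When $C$ is a sample correlation matrix, \eqref{eq:dual} is maximum likelihood estimation, also called Boltzmann machine learning.

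The forward problem is to compute $\Phi(J)$ for a given $J$. For orthogonally invariant $J$, it was studied in physics in \cite{MPR,OW}. Bhattacharya and Sen \cite{BhS} found the limit at high temperature, Fan and Wu \cite{FW} proved the replica-symmetric formula with an external field, and Fan, Misiakiewicz, Wang, and Wen \cite{FMWW} gave an explicit temperature range for it. The limit at all temperatures was obtained recently by OpenAI \cite{OAI}. These results bound $S_n(C)$ from above, by restricting \eqref{eq:dual} to matrices that commute with $C$. They give no lower bound, since the infimum runs over $\binom n2$ couplings that are chosen after seeing $C$.

Less is known about the inverse problem. Summing the loop diagrams of the small-correlation expansion of Sessak and Monasson \cite{SM} suggests
\begin{equation}\label{eq:logdet}
S_n(C)\approx n\log2+\frac12\log\det C,
\end{equation}
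which corresponds to the mean-field inversion $J\approx-C^{-1}$ of \cite{KR}; see \cite{NZB} for a review. When the sample size is proportional to $n$, replica predictions are available for estimators that fit one spin at a time \cite{BO}, and the threshold for existence of the maximum likelihood estimator is known for logistic regression \cite{CS}. We know of no corresponding result for the full Ising likelihood.

The question is also a geometric one. Membership in $\CUT_n$ is NP-complete \cite{Pit}, and the standard relaxation \cite{GW} is the elliptope $\cE_n\supset\CUT_n$ of positive semidefinite matrices with unit diagonal. To fit $\cE_n$ inside $\CUT_n$, one must shrink it towards the identity by a factor of order $\log n$ \cite{AMMN}. Even in a Gaussian direction, the support functions of the two bodies differ by a constant factor \cite{MS}. Volumes have been computed for small $n$ and for certain relaxations \cite{DL,KLS}. To our knowledge, the volume radius of $\CUT_n$ was known only up to a constant factor. In the bipartite setting of Bell inequalities, random quantum correlations are known to lie a constant factor outside the classical polytope \cite{GLPV}.

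In this work we solve \eqref{eq:dual} to leading order for orthogonally invariant $C$, whatever its spectrum. We show that \eqref{eq:logdet} is exact for a class of spectra that contains the spectrum of a typical point of $\cE_n$, and we deduce the volume radius of $\CUT_n$. The method also applies to sample correlations of binary data, which are not orthogonally invariant.

\subsection{Model and main results}

Say that deterministic diagonal matrices $D=D_n$ \emph{converge strongly} to a compactly supported law $\mu$ if their empirical eigenvalue distributions converge weakly to $\mu$, and their extreme eigenvalues converge to the extreme points of its support. Throughout, $O$ is a Haar-distributed orthogonal matrix. By \cite[Theorem 1.1]{OAI}, if $D$ converges strongly to $\mu$, then
\begin{equation}\label{eq:F}
\cF(\mu)=\lim_{n\to\infty}\frac1n\Phi(O^\top DO)
\end{equation}
exists almost surely and in expectation, and depends only on $\mu$. That theorem also expresses $\cF(\mu)$ by a Parisi-type formula in the R-transform of $\mu$. (Our $\cF$ exceeds the one in \cite{OAI} by $\log 2$.) Our proofs use only the existence of the limit.

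\begin{assumption}\label{assump}
The random symmetric matrix $C$ has unit diagonal, and $\|C-O^\top DO\|\to0$ in probability. Here $D$ converges strongly to a law $\nu$ with mean one.
\end{assumption}

The diagonal entries of $O^\top DO$ tend to one uniformly, so $C$ may be obtained from it by resetting or by normalizing the diagonal. Write $Q_\mu$ for the quantile function of $\mu$, and $\nu_t$ for the image of $\nu$ under $x\mapsto1+t(x-1)$. Define
\begin{equation}\label{eq:S}
\cS(\nu)=\inf_\mu\Big\{\cF(\mu)-\frac12\int_0^1Q_\mu(s)Q_\nu(s)\,ds\Big\},\qquad
t_*(\nu)=\sup\{t\ge0:\cS(\nu_t)>-\infty\},
\end{equation}
where $\mu$ ranges over compactly supported laws.

\begin{theorem}\label{thm:main}
Let $C$ satisfy Assumption \ref{assump}.
\begin{enumerate}[(a)]
\item If $t_*(\nu)<1$, then $\P[C\in\CUT_n]\to0$.
\item If $t_*(\nu)>1$, then $C$ is an interior point of $\CUT_n$ with probability tending to one, and $S_n(C)/n\to\cS(\nu)$ in probability.
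\end{enumerate}
\end{theorem}

Since $t_*(\nu_t)=t_*(\nu)/t$, the ray $I+t(C-I)$ leaves the cut polytope at $t=t_*(\nu)+o(1)$.

The functional $\cS$ can often be evaluated in closed form. For $\alpha\ge1$, let $\MP_\alpha$ be the Marchenko--Pastur law with mean $1$ and variance $1/\alpha$. Write $\nu\preceq\nu'$ if $\int\chi\,d\nu\le\int\chi\,d\nu'$ for every convex $\chi$.

\begin{proposition}\label{prop:explicit}
For every compactly supported law $\nu$ on $[0,\infty)$ with mean one,
\[\cS(\nu)\le\log2+\frac12\int\log x\,\nu(dx).\]
Equality holds if $\nu\preceq\MP_1$. In particular $\cS(\MP_1)=\log2-\frac12$. For every $\alpha>1$ we have $\MP_\alpha\preceq\MP_1$ and $t_*(\MP_\alpha)>1$.
\end{proposition}

Positive definiteness is thus not sufficient in general: the bound is negative for $\nu=\frac12\delta_{0.02}+\frac12\delta_{1.98}$. It is nearly sufficient for all but a vanishing fraction of the elliptope.

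\begin{theorem}\label{thm:volume}
Let $C$ be uniformly distributed on $\cE_n$. For every fixed $t\in(0,1)$, we have $\P[I+t(C-I)\in\CUT_n]\to1$. Consequently
\[\lim_{n\to\infty}\Big(\frac{\vol\CUT_n}{\vol\cE_n}\Big)^{1/\binom n2}=1,\qquad
(\vol\CUT_n)^{1/\binom n2}=(1+o(1))\,e^{1/4}\sqrt{\frac{2\pi}{n}}.\]
\end{theorem}

For comparison, taking the signs of a Gaussian vector with covariance $C$ reaches $t=2/\pi$.

Our last result concerns data. Let $\xi^1,\ldots,\xi^m$ be independent and uniform on $\{\pm1\}^n$, and put $\hC=m^{-1}\sum_{a}\xi^a(\xi^a)^\top$. The average log-likelihood of the Ising model with couplings $J$ is $\ell(J)=\frac12\Tr J\hC-\Phi(J)$. It fails to have a maximizer exactly when $\hC$ lies on a proper face of $\CUT_n$. Equivalently, there is a non-diagonal $J$ for which every $\xi^a$ maximizes $\sigma^\top J\sigma$. This always happens when $m<n$, as one may take the projection onto the span of the data \cite{KS}.

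\begin{theorem}\label{thm:data}
Suppose $m/n\to\alpha\in(1,\infty)$. With probability tending to one, the maximum likelihood estimator exists, and no non-diagonal $J$ has all of $\xi^1,\ldots,\xi^m$ as ground states. Moreover, $-n^{-1}\max_J\ell(J)$ and $-n^{-1}\ell(-\hC^{-1})$ both converge in probability to
\[\cS(\MP_\alpha)=\log2-\frac12-\frac{\alpha-1}2\log\Big(1-\frac1\alpha\Big).\]
\end{theorem}

So the projection rule has the optimal capacity for ground states, and mean-field inversion attains the maximum likelihood to leading order all the way down to the threshold. The same holds if an external field is fitted too, since a field on $n$ spins is a coupling to one further spin. We do not treat the critical cases $t_*(\nu)=1$ and $\alpha=1$.

\subsection{Overview of the proof}

We write $C$, up to a small error, as a function of a sample covariance matrix $\hC$ built from a Gaussian matrix $g$. After adding a ridge penalty to \eqref{eq:dual}, the minimizer $J$ is a Lipschitz function of $g$ that commutes with signed permutations. The main step is to show that $\Phi(J)$ is asymptotically at least the orthogonally invariant free energy of the part of $J$ that is a function of $\hC$.

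We bound $\Phi(J)$ below by testing it against a trial measure on the hypercube. This measure is nearly optimal for the spectral part of $J$, and it depends smoothly on each entry of the data. Smoothness implies that the low-degree terms of its correlation matrix $\Gamma$ detect only the spectral part of $J$. The difficulty is that, at low temperature, $\Gamma$ can have eigenvalues of order $n$. Errors in $J$ must therefore be small in operator norm, and we prove a general bound for this purpose. The same bound later converts approximate membership in $\CUT_n$ into exact membership.

Several ideas are borrowed. Expansions of equivariant functions over graphs are standard in the analysis of low-degree algorithms \cite{AMP,MW}. Our norm bound is modeled on Haagerup's inequality \cite{Haa,BiS}, and the random spectral parameter in its proof resembles the barrier of \cite{BSS}. We use Lindeberg's method as in \cite{Cha}, and integration by parts on the orthogonal group, which is also central in \cite{OAI}. Proposition \ref{prop:explicit} is a second moment computation in the manner of \cite{BhS,FW}.

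Section \ref{sec:prelim} states the tools, whose proofs are in the appendices. Section \ref{sec:trial} constructs the trial measures, Section \ref{sec:corr} computes their correlations, and Section \ref{sec:proof} proves the three theorems.

\subsection*{Notation}
We write $\|\cdot\|$ for the Euclidean and operator norms and $\Fn{\cdot}$ for the Frobenius norm. For a vector $u$ of any length, $|u|_p=(n^{-1}\sum_v|u_v|^p)^{1/p}$. Brackets $\langle\cdot\rangle$ denote Gibbs averages over one or more independent replicas. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with the other parameters fixed.

\section{Preliminaries}\label{sec:prelim}

\subsection{The entropy functional}

For a bounded function $f$ on a probability space, write $\cF(f)$ for the value of $\cF$ at the law of $f$. The function $\Phi$ is convex and $|\Phi(J)-\Phi(J')|\le\frac n2\|J-J'\|$. Hence $f\mapsto\cF(f)$ is convex and Lipschitz in the supremum norm. If $c$ is a function on the same space with law $\nu$, the rearrangement inequality gives
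\begin{equation}\label{eq:rearr}
\cF(f)-\frac12\int fc\ \ge\ \cS(\nu).
\end{equation}
If $\nu\preceq\nu'$, then $\int_s^1Q_\nu\le\int_s^1Q_{\nu'}$ for all $s$, with equality at $s=0$. Since $Q_\mu$ is nondecreasing, this implies $\cS(\nu)\ge\cS(\nu')$. The map $t\mapsto\cS(\nu_t)$ is therefore nonincreasing, and it is concave as an infimum of affine functions. Finally, $\Phi(\beta J)\le\beta\Phi(J)$ for $\beta\ge1$, so $\cS(\nu)$ is either nonnegative or $-\infty$.

\subsection{Equivariant functions of a Gaussian matrix}\label{sec:equi}

Let $m/n\to\alpha>1$, and let $g\in\R^{m\times n}$ have independent standard Gaussian entries. We index them by the edges $e$ of the complete bipartite graph on $\cV=[n]\sqcup[m]$. Fix an odd Lipschitz function $\phi$ with $\E\phi(g_e)^2=1$, apply it entrywise, and set
\[\Xi=\phi(g),\qquad W=\frac1{\sqrt m}\begin{pmatrix}0&\Xi^\top\\ \Xi&0\end{pmatrix},\qquad \hC=\frac1m\Xi^\top\Xi.\]
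The spectrum of $\hC$ almost surely converges strongly to $\MP_\alpha$ \cite{BaS}, whose support is an interval $I_\alpha\subset(0,4)$. By Gaussian concentration, the event $\|W\|>3$ has exponentially small probability, and it contributes $o(1)$ to all the expectations below. Let $\tC$ be $\hC$ with its eigenvalues clipped to $I_\alpha$. Functions on $I_\alpha$ are always integrated against $\MP_\alpha$.

A function $X=X(g)\in\R^{n\times n}$ is \emph{equivariant} if $X(P'gP^\top)=PX(g)P^\top$ for all signed permutation matrices $P,P'$. It is \emph{$L$-regular} if it is also symmetric and
\[\Fn{X(g)-X(g')}\le Ln^{-1/2}\Fn{g-g'},\qquad |\E\Tr X|\le Ln.\]
A sequence is \emph{regular} if it is $L$-regular for some $L$ independent of $n$. Lipschitz functions act on symmetric matrices as Lipschitz maps for $\Fn{\cdot}$. Hence $f(\tC)$, which is a block of a Lipschitz function of $W$, is regular whenever $f$ is Lipschitz. We write
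\[(X,Y)=n^{-1}\E\Tr X^\top Y,\qquad\|X\|_2^2=(X,X).\]

Expand $X_{ij}=\sum_\ba\widehat X(\ba,i,j)h_\ba(g)$ in orthonormal Hermite polynomials. We view the multi-index $\ba$ as a multigraph with roots $i,j$. Let $V(\ba,i,j)$ consist of $i$, $j$, and the endpoints of the edges of $\ba$. If $X$ is equivariant, then $\widehat X(\ba,i,j)=0$ unless the set of odd-degree vertices is $\{i\}\triangle\{j\}$. We consider only such rooted graphs. In them, $i$ and $j$ are connected. A rooted graph is a \emph{chain} if it cannot be written as $\ba=\bb+\bc$, where $\bc\ne0$ has at most one vertex in $V(\bb,i,j)$.

Let $X^\circ$ be the part of the expansion supported on chains. Let $X^{(k)}$ be the part supported on graphs with exactly $k$ \emph{distinct} edges. For $\rho\in[0,1]$, define
\[T_\rho X=\sum_{k\ge0}\rho^kX^{(k)}=\E[X(g^\rho)\mid g],\]
where $g^\rho$ keeps each entry of $g$ with probability $\rho$ and resamples it otherwise. The operator $T_\rho$ preserves $L$-regularity. Poincar\'e's inequality gives $\sum_kk\|X^{(k)}\|_2^2\le L^2m/n$, and so
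\begin{equation}\label{eq:noise}
\|X-T_\rho X\|_2^2\le(1-\rho)L^2m/n.
\end{equation}
The next three propositions are proved in Appendix \ref{app:equi}. They hold along any subsequence of $n$.

\begin{proposition}\label{prop:chain}
If $X$ is regular, then $\|X-X^\circ\|_2\to0$.
\end{proposition}

\begin{proposition}\label{prop:norm}
\begin{enumerate}[(a)]
\item If $X$ is regular, then
\[\limsup_{n\to\infty}\E\|X\|\le\sum_{k\ge0}(k+1)^{3/2}\limsup_{n\to\infty}\|X^{(k)}\|_2.\]
\item Let $\omega_L(\delta)=\limsup_n\sup\{\E\|X\|:X\text{ is $L$-regular},\ \|X\|_2\le\delta\}$. For each $L$, we have $\omega_L(\delta)\to0$ as $\delta\to0$.
\end{enumerate}
\end{proposition}

For a set $S$ of edges, write $W_S=\prod_{e\in S}W_e$. Let $P_0=I$. For $k\geq1$ and $i,j\in[n]$, let $(P_k)_{ij}=\alpha^{k/2}\sum_SW_S$, where $S$ runs over self-avoiding paths from $i$ to $j$ with $2k$ edges.

\begin{proposition}\label{prop:paths}
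Let $p_k$ be the orthonormal polynomials of $\MP_\alpha$, with positive leading coefficients. Then $\|P_k-p_k(\tC)\|_2\to0$ and $\sup_{I_\alpha}|p_k|\le(2k+1)^{3/2}$.
\end{proposition}

\subsection{Delocalization under orthogonally invariant couplings}

We identify $\sigma\in\{\pm1\}^n$ with a vector in $\R^\cV$ by appending zeros. The following estimate holds at every temperature and is proved in Appendix \ref{app:haar}.

\begin{proposition}\label{prop:deloc}
Suppose $\phi(x)=x$. Let $f$ be a polynomial, and let $\langle\cdot\rangle$ be the Gibbs average for the couplings $f(\hC)$. For each integer $a\ge0$,
\[\E\big[\mathbf 1\{\|W\|\le3\}\,\langle|W^a\sigma|_4^4\rangle\big]=O(1).\]
\end{proposition}

\section{Smooth trial measures}\label{sec:trial}

Fix a polynomial $f(x)=\sum_{a=0}^df_ax^a$ with $d\ge1$, so that $\sigma^\top f(\hC)\sigma=\sum_af_a\|W^a\sigma\|^2$. We replace the vectors $W^a\sigma$ by auxiliary variables, tied to $W$ by a penalty with bounded derivatives.

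Fix a smooth even convex function $\psi_1$ that vanishes exactly on $[-1,1]$ and has slope $1$ on $[2,\infty)$. Given $\delta\in(0,1)$ and $R,K,B\ge1$, let $\psi(x)=\delta\psi_1(x/\delta)$. Let $\bar u$ denote the vector $u$ with its entries clipped to $[-B,B]$. For $u^0=\sigma$ and $u^1,\ldots,u^d\in\R^\cV$, put
\[r^a=W\bar u^a-u^{a+1},\qquad\Psi=\frac1n\sum_{a<d}\sum_{v\in\cV}\psi(r^a_v),\qquad U=\frac12\sum_{a\le d}f_a\|u^a\|^2,\]
\begin{equation}\label{eq:Z}
Z=\sum_\sigma\int\mathbf 1\Big\{\max_a|u^a|_4\le R\Big\}\,e^{U-Kn\Psi}\,\frac{du^1\cdots du^d}{(2\delta)^{d|\cV|}}.
\end{equation}
The \emph{trial measure} is the Gibbs measure $\langle\cdot\rangle$ of \eqref{eq:Z}. Let $\pi$ be its $\sigma$-marginal and $\Gamma=\langle\sigma\sigma^\top\rangle\in\R^{n\times n}$. The matrix $\Gamma$ is equivariant.

Write $\partial_e=\partial_{vw}$ for the derivative in the entry $W_{vw}=W_{wv}$. Then
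\begin{equation}\label{eq:deriv}
\partial_{vw}(Kn\Psi)=\sum_{a<d}\big(y^a_v\bar u^a_w+\bar u^a_vy^a_w\big),\qquad y^a=K\psi'(r^a).
\end{equation}
These expressions and all their further derivatives are bounded uniformly in $n$ and $W$. The same is therefore true of the derivatives of $\log Z$ and of $\Gamma_{ij}$ of any fixed positive order. The bounds are uniform for $K$ in a bounded set.

\begin{lemma}\label{lemma:trial}
For every $\eps>0$ there are $R,\delta,B$ and a bounded sequence $K=K_n$ such that
\[\liminf_{n\to\infty}\Big\{\frac1n\E H(\pi)+\frac12\big(\Gamma,f(\tC)\big)\Big\}\ge\cF(f)-\eps.\]
\end{lemma}

\begin{proof}
In this proof, $\lesssim$ hides constants that depend only on $f,\alpha,\phi$. The constant $R$ will depend only on $f$ and $\alpha$. Given a small $\delta$, choose $K_0\ge1$ with $(2\delta)^{-1}\int e^{-K_0\psi}\le e^\delta$. Put $K_1=K_0\exp(\delta^{-4})$ and $B=K_1/\delta$, and consider $K\in[K_0,K_1]$.

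\medskip\noindent{\bf Lower bound for $Z$.} We claim that
\begin{equation}\label{eq:Zlower}
\cF(f)-n^{-1}\E\log Z\lesssim\delta+o(1).
\end{equation}
Replacing one entry of $\Xi$ by a standard Gaussian changes $\E\log Z$ by $O(n^{-3/2})$, by a third-order Taylor expansion. So we may assume $\phi(x)=x$.

By Proposition \ref{prop:deloc}, we can fix $R$ so that the following holds with probability at least $1/2$: $\|W\|\le3$, and the configurations with $\max_{a\le d}|W^a\sigma|_4\le R-1$ carry at least half of $e^{\Phi(f(\hC))}$. For such a $\sigma$, generate $u^{a+1}=Wu^a+\zeta^{a+1}$, where the entries of the $\zeta^a$ are independent and uniform on $[-\delta,\delta]$. The law of $(u^1,\ldots,u^d)$ has density $(2\delta)^{-d|\cV|}$ on its support. The rows of $W^b$ have norm at most $3^b$, so $\E_\zeta|u^a-W^a\sigma|_4^4\lesssim\delta^4$.

With probability at least $1/2$ over $\zeta$, the constraint in \eqref{eq:Z} therefore holds and $|U-\frac12\sigma^\top f(\hC)\sigma|\lesssim\delta n$. In that case $|u^a-\bar u^a|_2\le R^2/B$. Since $r^a=W(\bar u^a-u^a)-\zeta^{a+1}$, this gives $K\Psi\lesssim K/B\le\delta$. Hence $\Phi(f(\hC))-\log Z\lesssim\delta n+1$ with probability at least $1/2$. Now $\Phi(f(\hC))/n\to\cF(f)$ by \eqref{eq:F}, and $\log Z$ has variance $O(n)$ by Poincar\'e's inequality. This proves \eqref{eq:Zlower}.

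\medskip\noindent{\bf Choice of $K$.} Fix $\sigma$, and integrate $e^{-Kn\Psi}$ over $u^d,\ldots,u^1$ in this order. With the normalization of \eqref{eq:Z}, the total mass is at most $e^{\delta d|\cV|}$. The Gibbs variational principle then gives
\begin{equation}\label{eq:Zupper}
\log Z\le H(\pi)+\langle U\rangle+\delta d|\cV|\lesssim n.
\end{equation}
Since $\partial_K\log Z=-n\langle\Psi\rangle$, the bounds \eqref{eq:Zlower} and \eqref{eq:Zupper} show that $\int_{K_0}^{K_1}\E\langle\Psi\rangle\,dK\lesssim1$ for large $n$. We can thus choose $K\in[K_0,K_1]$ with
\begin{equation}\label{eq:penalty}
K\,\E\langle\Psi\rangle\lesssim\delta^4.
\end{equation}

\medskip\noindent{\bf The residuals are small.} Take a smooth odd function $\theta$ with $\theta(x)=0$ for $|x|\le3\delta$, $\theta(x)=x$ for $|x|\ge4\delta$, $0\le\theta(x)/x\le1$, and $|\theta'|\lesssim1$. We have $\psi(x)\ge|x|-2\delta$ and $0\le\psi''\lesssim1/\delta$. It follows that $|\theta|\le3\psi$ and $|\theta'|+(\psi')^2\lesssim\psi/\delta$. Fix $a<d$ and let $\vartheta=\theta(r^a)$. When $\|W\|\le3$ we have $|r^a|_2\lesssim1$, and so
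\begin{equation}\label{eq:norms}
|\vartheta|_1\lesssim\Psi,\qquad|\vartheta|_{4/3}\le|\vartheta|_1^{1/2}|\vartheta|_2^{1/2}\lesssim\Psi^{1/2},\qquad|y^b|_2\lesssim K(\Psi/\delta)^{1/2}.
\end{equation}
The inequality $x^2\le16\delta^2+x\theta(x)$ gives
\[|r^a|_2^2\le16\delta^2+n^{-1}\vartheta^\top W\bar u^a+R|\vartheta|_{4/3}.\]

We treat the middle term by approximate integration by parts. The second derivative of $\langle\vartheta_v\bar u^a_w\rangle$ in $W_{vw}$ is $O(\langle1+|r^a_v|\rangle)$. Shifting $W_{vw}$ by $s$ changes this bound by a factor $e^{O(|s|)}$, and its mean square, averaged over $v$, is $O(1)$. A second-order Taylor expansion in each $W_{vw}$ therefore yields
\[\frac1n\E\langle\vartheta^\top W\bar u^a\rangle=\frac1{nm}\sum_{v,w}\E\,\partial_{vw}\langle\vartheta_v\bar u^a_w\rangle+O(n^{-1/2}),\]
where the sum is over ordered adjacent pairs. Now apply \eqref{eq:deriv}, the bound $|y^b_v|\le K$, and H\"older's inequality. If $\tilde y^b$ denotes a second replica of $y^b$, the right side is
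\[\lesssim\E\Big\langle\frac\Psi\delta+K|\vartheta|_1+|\vartheta|_{4/3}\sum_b\big(|y^b|_2+|\tilde y^b|_2\big)\Big\rangle+o(1)\lesssim\frac K\delta\E\langle\Psi\rangle+o(1),\]
by \eqref{eq:norms}. With \eqref{eq:penalty}, we obtain $\E\langle|r^a|_2^2\rangle\lesssim\delta^2+o(1)$.

Finally, $u^{a+1}-W^{a+1}\sigma=W(u^a-W^a\sigma)+W(\bar u^a-u^a)-r^a$. By induction, $\E\langle|u^a-W^a\sigma|_2\rangle\lesssim\delta+o(1)$. Hence $|n^{-1}\E\langle U\rangle-\frac12(\Gamma,f(\tC))|\lesssim\delta+o(1)$. Combining this with \eqref{eq:Zlower} and \eqref{eq:Zupper}, and taking $\delta$ small, proves the lemma.
\end{proof}

\section{Correlations of the trial measures}\label{sec:corr}

Let $X$ be regular, and pass to a subsequence along which $b_k=\lim_n(X,P_k)$ exists for every $k$. Bessel's inequality gives $\sum_kb_k^2<\infty$. By Proposition \ref{prop:paths}, for $\rho<1$ the series
\begin{equation}\label{eq:frho}
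f_\rho=\sum_{k\ge0}\rho^{2k}b_kp_k
\end{equation}
converges uniformly on $I_\alpha$. The goal of this section is the following inequality.

\begin{lemma}\label{lemma:sym}
For every $\rho\in(0,1)$,
\[\liminf_{n\to\infty}\frac1n\E\Phi(X)\ge\cF(f_\rho)-\frac12\limsup_{n\to\infty}\E\|X-T_\rho X\|.\]
\end{lemma}

Until the end of the proof, $\Gamma$ comes from an arbitrary trial measure with fixed $f,R,\delta,B$ and bounded $K$.

\subsection{Low-degree terms}

Let $\E_S$ average over the entries indexed by a set $S$ of $k$ edges, and let $\partial_S=\prod_{e\in S}\partial_e$. If $F(W)$ has bounded derivatives of order $k+1$, then
\begin{equation}\label{eq:taylor}
\prod_{e\in S}(1-\E_e)F=W_S\,\E_S[\partial_SF]+O_{L^2}\big(n^{-(k+1)/2}\big).
\end{equation}
To see this, write the left side as the average, over independent copies $W'_e$, of the integral of $\partial_SF$ over the box $\prod_{e\in S}[W'_e,W_e]$. Then replace the integrand by $\E_S[\partial_SF]$.

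\begin{lemma}\label{lemma:bounded}
There is $\rho_0>0$ such that $\|T_{\rho_0}\Gamma\|_2=O(1)$.
\end{lemma}
\begin{proof}
Let $\cU=\{\bar u^a,y^a:a<d\}$. These vectors have bounded entries, and $\bar u^0=\sigma$. For $z\in\cU$ put $M^z=\langle zz^\top\rangle$. Let primes denote replicas from the trial measure with disorder $g^{\rho^2}$, and set
\[N_\rho=\sum_{z\in\cU}\E\Fn{T_\rho M^z}^2=\sum_{z\in\cU}\E\langle(z^\top z')^2\rangle.\]
For $v\ne w$, the entry $M^z_{vw}$ changes sign when all entries of $g$ at the vertex $v$ change sign. So every term in its expansion contains an edge $vx$, and by \eqref{eq:taylor},
\[\E(T_\rho M^z_{vw})^2\le\sum_x\E\big(T_\rho(1-\E_{vx})M^z_{vw}\big)^2\le\frac{2\rho^2}m\sum_x\E\big(T_\rho\partial_{vx}M^z_{vw}\big)^2+O(n^{-1}).\]
Sum this over $v$ and $w$. The diagonal entries and the terms with $x=w$ contribute $O(n)$. When $w\notin\{v,x\}$, we have $\partial_{vx}z_w=0$, while $\partial_{vx}z_v$ is $0$ or $K\psi''(r^a_v)\bar u^a_x$. By \eqref{eq:deriv}, $\partial_{vx}M^z_{vw}$ is then a sum of $O(1)$ terms $\langle s_vz_w\tilde z_x\rangle$. Here $s$ is a vector with bounded entries that depends on two replicas, and $\tilde z\in\cU$ is evaluated at one of them. For each such term,
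\[\sum_{v,w,x\in\cV}\E\big(T_\rho\langle s_vz_w\tilde z_x\rangle\big)^2=\E\big\langle(s^\top s')(z^\top z')(\tilde z^\top\tilde z')\big\rangle=O(nN_\rho)\]
by Cauchy--Schwarz. Thus $N_\rho\le O(n)+O(\rho^2N_\rho)$, with constants independent of $\rho$. For small $\rho$ this gives $N_\rho=O(n)$.
\end{proof}

\begin{lemma}\label{lemma:lowdeg}
For each $k\geq0$ there is a bounded sequence $\gamma_{k,n}$ such that, for every regular $Y$,
\[(\Gamma^{(2k)},Y)=\gamma_{k,n}(P_k,Y)+o(1),\qquad(\Gamma^{(2k+1)},Y)=o(1).\]
\end{lemma}
\begin{proof}
We have $\Gamma^{(0)}=I$. Fix $l\ge1$. By Lemma \ref{lemma:bounded}, $\|\Gamma^{(l)}\|_2=O(1)$. By Proposition \ref{prop:chain}, we may therefore replace $\Gamma^{(l)}$ by its part supported on chains.

Being a chain depends only on the roots and the set $S$ of distinct edges. By \eqref{eq:taylor}, the part of $\Gamma_{ij}$ with edge set $S$, where $|S|=l$, is
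\[W_S\,\E[\partial_S\Gamma_{ij}]+O_{L^2}(n^{-(l+1)/2}).\]
A chain is connected, so it has at most $l+1$ vertices. Chains with at most $l$ vertices contribute $O(n^{-1}n^ln^{-l})=o(1)$ to the squared norm $\|\cdot\|_2^2$. A chain with $l+1$ vertices is a tree, and hence is a path from $i$ to $j$. This forces $l=2k$. The error terms of these paths contribute $O(n^{-1}n^{l+1}n^{-l-1})=o(1)$. By permutation symmetry, the bounded number $\E[\partial_S\Gamma_{ij}]$ is the same for all paths. So the main terms add up to $\gamma_{k,n}P_k$.
\end{proof}

\subsection{Extrapolation in the noise level}

\begin{proof}[Proof of Lemma \ref{lemma:sym}]
We first show that, for every $\rho\in(0,1)$,
\begin{equation}\label{eq:spectral}
(\Gamma,T_\rho X)-(\Gamma,f_\rho(\tC))\to0.
\end{equation}
It suffices to do so along a further subsequence on which $\gamma_{k,n}\to\gamma_k$ for all $k$. Lemmas \ref{lemma:bounded} and \ref{lemma:lowdeg} and dominated convergence give
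\begin{equation}\label{eq:smallrho}
(\Gamma,T_sX)\to\sum_ks^{2k}\gamma_kb_k\qquad\text{for }0<s<\rho_0.
\end{equation}
Since $\Gamma$ is positive semidefinite with trace $n$, we have $|(\Gamma,Y)|\le\E\|Y\|$ for every $Y$.

To identify $\gamma_k$, take $Y=p_k(\tC)$. Propositions \ref{prop:paths} and \ref{prop:norm} give $\E\|T_sY-s^{2k}Y\|\to0$. Applying \eqref{eq:smallrho} to $Y$ in place of $X$, we find
\[\gamma_k=\lim_{n\to\infty}(\Gamma,p_k(\tC)),\qquad|\gamma_k|\le(2k+1)^{3/2}.\]
Therefore $(\Gamma,f_\rho(\tC))\to\sum_k\rho^{2k}\gamma_kb_k$.

Consider the space of sequences with norm $\sum_k(k+1)^{3/2}|z_k|$. The sequences $(s^k)_{k\geq0}$ with $0<s<\rho_0$ span a dense subspace. Indeed, a continuous functional that annihilates them is given by a power series with polynomially bounded coefficients that vanishes on $(0,\rho_0)$. So for every $\eps>0$ there are finitely many $a_j\in\R$ and $s_j\in(0,\rho_0)$ with
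\[\sum_k(k+1)^{3/2}\Big|\rho^k-\sum_ja_js_j^k\Big|\le\eps.\]
The sequence $T_\rho X-\sum_ja_jT_{s_j}X$ is regular. Its Lipschitz constant may be large, but that constant does not appear in Proposition \ref{prop:norm}(a). Its expected operator norm is thus at most $\eps\sup_n\|X\|_2+o(1)$. Using \eqref{eq:smallrho} at each $s_j$ and letting $\eps\to0$ gives $(\Gamma,T_\rho X)\to\sum_k\rho^{2k}\gamma_kb_k$. This proves \eqref{eq:spectral}.

Now choose a polynomial $f$ within $\eps$ of $f_\rho$ on $I_\alpha$, and take the trial measure of Lemma \ref{lemma:trial}. The Gibbs variational principle and \eqref{eq:spectral} give
\[\frac1n\E\Phi(X)\ge\frac1n\E H(\pi)+\frac12(\Gamma,X)\ge\frac1n\E H(\pi)+\frac12(\Gamma,f(\tC))-\frac\eps2-\frac12\E\|X-T_\rho X\|-o(1).\]
Apply Lemma \ref{lemma:trial} and let $\eps\to0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:volume}, and \ref{thm:data}}\label{sec:proof}

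Call a sequence of random symmetric matrices $M$ \emph{$s$-attainable} if, for every $\eps>0$, it can be coupled with random matrices $G\in\CUT_n$ such that
\[\limsup_{n\to\infty}\E\|G-M\|\le\eps,\qquad\liminf_{n\to\infty}n^{-1}\E S_n(G)\ge s.\]
This property passes to limits for the seminorm $\limsup_n\E\|\cdot\|$. By concavity of $S_n$, it also passes to conditional expectations.

\begin{lemma}\label{lemma:attain}
In the setting of Section \ref{sec:equi}, let $c$ be a Lipschitz function on $I_\alpha$ whose law $\nu$ has $\cS(\nu)>-\infty$. Then $M=c(\tC)$ is $\cS(\nu)$-attainable.
\end{lemma}
\begin{proof}
For $\eta>0$, let $J$ be the unique symmetric minimizer of
\[\Phi(J)-\frac12\Tr JM+\frac\eta4\Fn J^2,\]
and let $V$ be the minimum value. Let $G\in\CUT_n$ be the correlation matrix of the Ising model with couplings $J$. The first-order condition is $M=G+\eta J$. Since $\Phi(J)=S_n(G)+\frac12\Tr JG$, we obtain
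\begin{equation}\label{eq:V}
V=S_n(G)-\frac1{4\eta}\Fn{M-G}^2.
\end{equation}
The map $J\mapsto G$ is monotone because $\Phi$ is convex. Hence $\eta J$ is a $1$-Lipschitz function of $M$. It is equivariant by uniqueness, and its trace is $\Tr M-n$. So $M-G=\eta J$ is $L$-regular, with $L$ independent of $\eta$.

Take a subsequence that attains $\liminf_n\E V/n$ and along which the limits $b_k=\lim_n(J,P_k)$ exist. By Proposition \ref{prop:paths} and polynomial approximation of $c$,
\[(J,M)\to\sum_kb_k\int cp_k=\lim_{\rho\uparrow1}\int f_\rho c.\]
By \eqref{eq:noise} and Proposition \ref{prop:norm}(b), $\limsup_n\E\|J-T_\rho J\|\to0$ as $\rho\uparrow1$. Lemma \ref{lemma:sym} and \eqref{eq:rearr} now give
\[\liminf_{n\to\infty}\frac1n\E V\ge\liminf_{\rho\uparrow1}\Big\{\cF(f_\rho)-\frac12\int f_\rho c\Big\}\ge\cS(\nu)\ge0.\]
It follows from \eqref{eq:V} that $\liminf_n\E S_n(G)/n\ge\cS(\nu)$, and that $\|M-G\|_2^2\le4\eta$ for large $n$. Thus $\limsup_n\E\|M-G\|\le\omega_L(2\sqrt\eta)$, which tends to zero with $\eta$.
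\end{proof}

\begin{lemma}\label{lemma:haar}
If $D$ converges strongly to a law $\nu$ with mean one and $\cS(\nu)>-\infty$, then $O^\top DO$ is $\cS(\nu)$-attainable.
\end{lemma}
\begin{proof}
Suppose first that the support of $\nu$ is an interval. Then $Q_\nu$ is continuous on $[0,1]$, and the sorted entries of $D$ are uniformly within $o(1)$ of $Q_\nu(i/n)$. Convolve the even $2$-periodic extension of $Q_\nu$ with a narrow symmetric uniform density. This gives a Lipschitz function $Q$ within $\eps$ of $Q_\nu$, whose law is $\preceq\nu$ by Jensen's inequality. Take $m=2n$ and $\phi(x)=x$, and couple $O$ with the sorted eigenvectors of $\hC$. Let $c$ be the composition of $Q$ with the distribution function of $\MP_2$. Then $c$ is Lipschitz and $\E\|c(\tC)-O^\top DO\|\le\eps+o(1)$. The claim follows from Lemma \ref{lemma:attain} and the monotonicity of $\cS$.

In general, replace each entry $d_i$ of $D$ by $1+\tau_i(d_i-1)$. The $\tau_i$ are independent, equal to $1$ with probability $1-\eps$, and uniform on $[0,1]$ otherwise. The new matrix $D'$ almost surely converges strongly to a law $\nu'\preceq\nu$ whose support is an interval. By the first case, $O^\top D'O$ is $\cS(\nu)$-attainable. So is its conditional expectation given $O$, which equals $I+(1-\eps/2)(O^\top DO-I)$. Let $\eps\to0$.
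\end{proof}

\begin{lemma}\label{lemma:exact}
Let $C$ be a random symmetric matrix with unit diagonal, and let $t>1$. Suppose that $I+t(C-I)$ is within $o(1)$ in operator norm, in probability, of an $s$-attainable sequence. Then $C$ is an interior point of $\CUT_n$ with probability tending to one, and $\liminf_nn^{-1}\E\max(S_n(C),0)\ge s/t$.
\end{lemma}
\begin{proof}
Let $A$ be symmetric with zero diagonal and $\|A\|<1/2$. The operator norm is submultiplicative for entrywise products. So the matrix $A'$ with entries $\sin(\pi A_{ij}/2)$ has $\|A'\|\le\sinh(\pi/4)<1$. The signs of a Gaussian vector with covariance $I+A'$ have correlation matrix $I+A$, by the arcsine law. Hence every such $I+A$ is an interior point of $\CUT_n$.

Now take $G$ from the definition of attainability, and write
\[C=\frac1tG+\Big(1-\frac1t\Big)(I+A),\qquad A=\frac{I+t(C-I)-G}{t-1}.\]
The matrix $A$ has zero diagonal, and $\P[\|A\|\ge1/2]\le2\eps/(t-1)+o(1)$. Outside this event, $C$ is an interior point and $S_n(C)\ge S_n(G)/t$ by concavity. Let $\eps\to0$.
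\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $\mu$, let $D'$ have the entries $Q_\mu((i-\frac12)/n)$, in the same order as those of $D$. Taking $J=O^\top D'O$ in \eqref{eq:dual} and using \eqref{eq:F}, we have in probability
\[\frac1nS_n(C)\le\cF(\mu)-\frac12\int_0^1Q_\mu Q_\nu+o(1).\]
If $t_*(\nu)<1$, the right side is negative for some $\mu$. This proves (a). In case (b), it shows that $S_n(C)/n\le\cS(\nu)+o(1)$ in probability.

For $1<t<t_*(\nu)$, Lemmas \ref{lemma:haar} and \ref{lemma:exact} show that $C$ is an interior point with probability tending to one, and that
\[\liminf_{n\to\infty}n^{-1}\E\max(S_n(C),0)\ge\cS(\nu_t)/t.\]
The concave function $t\mapsto\cS(\nu_t)$ is finite near $t=1$, and hence continuous there. Letting $t\downarrow1$, the lower bound in mean matches the upper bound in probability. Since $S_n(C)/n\le\log2$, convergence in probability follows.
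\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The Gram matrix of $n$ independent uniform unit vectors in $\R^m$, for $m\geq n$, has density
\[\frac{\Gamma(m/2)^n}{\pi^{n(n-1)/4}\prod_{j=0}^{n-1}\Gamma((m-j)/2)}\,(\det C)^{(m-n-1)/2}\]
on $\cE_n$, where $\Gamma$ is now Euler's function \cite[Chapter 5]{Mui}. For $m=n+1$ this is the uniform law. Such a $C$ is a Wishart matrix with its diagonal normalized, so it satisfies Assumption \ref{assump} with $\nu=\MP_1$. Proposition \ref{prop:explicit} gives $t_*(\MP_1)\ge1$. The first claim is thus Theorem \ref{thm:main}(b) applied to $I+t(C-I)$. It implies
\[(1-o(1))\,t^{\binom n2}\vol\cE_n\le\vol\CUT_n\le\vol\cE_n\]
for every $t<1$. Finally, the density above and Stirling's formula give
\[\log\vol\cE_n=\frac{n^2}4\Big(\log\frac{2\pi}n+\frac12\Big)+O(n\log n).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:data}]
Generate the data as the rows of $\mathrm{sign}(g)$. Let $\phi(x)$ be $\tanh(\lambda x)$, rescaled so that $\E\phi(g_e)^2=1$. The matrix $\mathrm{sign}(g)-\phi(g)$ has independent bounded centered entries, whose variance tends to zero as $\lambda\to\infty$. By the Bai--Yin theorem \cite{BaS}, the binary $\hC$ is therefore a limit, for $\limsup_n\E\|\cdot\|$, of the matrices $\tC$ built from these functions $\phi$.

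Let $\nu=\MP_\alpha$ and $1<t<t_*(\nu)$, which is possible by Proposition \ref{prop:explicit}. Lemma \ref{lemma:attain} with $c(x)=1+t(x-1)$ shows that $I+t(\hC-I)$ is $\cS(\nu_t)$-attainable. By Lemma \ref{lemma:exact}, $\hC$ is an interior point with probability tending to one. Letting $t\downarrow1$ also gives $\liminf_n\E S_n(\hC)/n\ge\cS(\nu)$.

On the other hand, $S_n(\hC)=-\max_J\ell(J)\le-\ell(-\hC^{-1})$. Proposition \ref{prop:upper} below bounds the last quantity by $n\cS(\nu)+o(n)$ in probability. Both convergence statements follow. The stated value comes from $\int\log x\,\MP_\alpha(dx)=-1-(\alpha-1)\log(1-1/\alpha)$.
\end{proof}

\appendix

\section{Analysis of equivariant functions}\label{app:equi}

Let $X_{\le d}$ be the part of the Hermite expansion with total degree at most $d$. Gaussian Poincar\'e's inequality, in its spectral form, gives
\begin{equation}\label{eq:tail}
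\|X-X_{\le d}\|_2^2\le\frac1{nd}\E\sum_e\Fn{\partial X/\partial g_e}^2.
\end{equation}
For $L$-regular $X$, the right side is at most $L^2m/(nd)$. In that case $\E X$ is a bounded multiple of the identity, and $u^\top Xu$ is $Ln^{-1/2}$-Lipschitz for each unit vector $u$. Gaussian concentration and a net of the sphere then give $\E\|X\|^2=O(1)$.

Permutations of $[n]$ and of $[m]$ split the rooted graphs of degree at most $d$ into a bounded number of orbits. An orbit of graphs with $v$ vertices has size of order $n^v$, and the coefficients of an equivariant $X$ are constant on it. Hence
\begin{equation}\label{eq:coef}
|\widehat X(\ba,i,j)|=O\big(n^{-(v-1)/2}\big)\|X\|_2,\qquad v=|V(\ba,i,j)|.
\end{equation}

\subsection{Proof of Proposition \ref{prop:chain}}

By \eqref{eq:tail}, it is enough to show that $\widehat X(\ba,i,j)=O(n^{-v/2})$ when $(\ba,i,j)$ is not a chain. Write $\ba=\bb+\bc$ as in the definition. Let $w$ be the common vertex. If there is none, let $w=i$ and count it as a vertex of $\bc$. The numbers of vertices of $(\bb,i,j)$ and of $\bc$ then satisfy $v_\bb+v_\bc=v+1$.

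To each vertex other than $w$, assign a class of $q=\lfloor n/v\rfloor$ vertices on the same side of $\cV$. The classes are disjoint and avoid $w$. Consider the embeddings that fix $w$ and send every other vertex into its class. Summing over their images, define
\[z=\sum_{\bc'}h_{\bc'},\qquad M=\sum_{(\bb',i',j')}h_{\bb'}\,e_{i'}e_{j'}^\top,\]
where $e_i$ are the coordinate vectors. Then $\E z^2=q^{v_\bc-1}$ and $\E\Fn M^2=q^{v_\bb-1}$. Moreover, $z$ is a centered function of entries of $g$ on which $M$ does not depend. Apply Poincar\'e's inequality to $\Tr X^\top M$ in those entries, with the others fixed. This gives
\[q^{v-1}|\widehat X(\ba,i,j)|=|\E[z\Tr X^\top M]|\le Ln^{-1/2}\big(\E z^2\cdot\E\Fn M^2\big)^{1/2}=Ln^{-1/2}q^{(v-1)/2},\]
as required.\qed

\subsection{Proof of Proposition \ref{prop:norm}}

\begin{lemma}\label{lemma:triple}
Let $X,Y,Z$ be equivariant polynomials of degree at most $d$. Then
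\[n^{-1}|\E\Tr XYZ|\le A_d\|X\|_2\|Y\|_2\|Z\|_2,\]
where $A_d$ does not depend on $n$. If all three are supported on chains and $Z=Z^{(k)}$, then $A_d$ may be replaced by $(k+1)^{3/2}+O(n^{-1/2})$.
\end{lemma}
\begin{proof}
Normalize the three norms to one, and expand the trace as
\[\frac1n\sum\widehat X(\ba_1,i,j)\,\widehat Y(\ba_2,j,l)\,\widehat Z(\ba_3,l,i)\,\E[h_{\ba_1}h_{\ba_2}h_{\ba_3}].\]
Let $V_1,V_2,V_3$ be the vertex sets of the three rooted graphs. In a nonzero term, every edge occurs in at least two of the graphs. So every vertex lies in at least two of the sets. If $N$ vertices lie in all three, the union has $(|V_1|+|V_2|+|V_3|-N)/2$ elements. By \eqref{eq:coef}, the terms with a given $N$ contribute $O(n^{(1-N)/2})$ in total.

If $N=0$, then $V_1$ is the disjoint union of $V_1\cap V_3\ni i$ and $V_1\cap V_2\ni j$, and no edge of $\ba_1$ joins these two sets. This is impossible, because the roots are connected. The first claim follows.

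For the second claim, only the terms with $N=1$ matter. Let $w$ be the common vertex. Every edge now occurs in exactly two graphs, with equal multiplicities. So the expectation equals one, and
\[\ba_1=\bb+\bc,\qquad\ba_2=\bc+\bd,\qquad\ba_3=\bd+\bb,\]
where $V(\bb,i,w)$, $V(\bc,j,w)$, and $V(\bd,l,w)$ meet pairwise only in $w$. We say that $\ba_1=\bb+\bc$ is a \emph{split} at $w$. The graphs $\bb$ and $\bd$ have at most $k$ distinct edges.

A chain $(\ba_1,i,j)$ has at most one split at $w$, since each component left after deleting $w$ contains a root. If there is a split, then $w$ lies on a fixed shortest path from $i$ to $j$, and the segment from $i$ to $w$ lies in $\bb$. So a chain has at most $k+1$ splits in which $\bb$ has at most $k$ distinct edges.

Let $\mathsf X_w$ be the matrix indexed by pairs $(\bb,i)$ and $(\bc,j)$ whose entry is $|\widehat X(\bb+\bc,i,j)|$ for such splits at $w$, and zero otherwise. Define $\mathsf Y_w$ and $\mathsf Z_w$ in the same way, with the restriction placed on $\bd$. Then $\sum_w\Fn{\mathsf X_w}^2\le(k+1)n$, and likewise for $\mathsf Y_w$ and $\mathsf Z_w$. By permutation symmetry and $m\ge n$, also $\Fn{\mathsf X_w}^2\le k+1$ for each $w$. The terms with $N=1$ are therefore bounded by
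\[\frac1n\sum_w\Tr\mathsf X_w\mathsf Y_w\mathsf Z_w\le\frac1n\sum_w\Fn{\mathsf X_w}\Fn{\mathsf Y_w}\Fn{\mathsf Z_w}\le(k+1)^{3/2}.\qedhere\]
\end{proof}

Taking $Z=(XY)^\top$, we see that equivariant polynomials of degree at most $d$ satisfy
\begin{equation}\label{eq:product}
\|XY\|_2\le A_{2d}\|X\|_2\|Y\|_2.
\end{equation}

\begin{lemma}[No outliers]\label{lemma:outlier}
Let $X$ be regular, and let $\Pi$ be its spectral projection for $(a,\infty)$. If $\|\Pi\|_2\to0$, then $\P[\lambda_{\max}(X)>a+\eps]\to0$ for every $\eps>0$.
\end{lemma}
\begin{proof}
Put $\kappa=2\eps^{-2}$. Let $z=z(X)$ be the unique number above $\lambda_{\max}(X)$ for which the resolvent $\cR=(zI-X)^{-1}$ has $\Tr\cR^2=\kappa n$. Then $\cR$ is a smooth function of $X$, with differential
\[Y\mapsto\cR Y\cR-\cR^2\,\frac{\Tr\cR^3Y}{\Tr\cR^3}.\]
Each of these two linear maps has Hilbert--Schmidt norm at most $\Tr\cR^2=\kappa n$. For the second, this uses $\Fn{M}\le\Tr M$ for $M\succeq0$. If $X$ is $L$-regular, the chain rule and \eqref{eq:tail} give
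\[\|\cR-\cR_{\le d}\|_2^2\le4L^2\kappa^2/d.\]
Also, $\cR$ is equivariant and $\|\cR\|_2^2=\kappa$. By Cauchy--Schwarz and \eqref{eq:product},
\[\|\Pi\cR\|_2\le\|\cR-\cR_{\le d}\|_2+\|\Pi\|_2^{1/2}\,\|(\cR_{\le d})^2\|_2^{1/2}\le\frac{2L\kappa}{\sqrt d}+o(1).\]
As $d$ is arbitrary, $\|\Pi\cR\|_2\to0$. On the event $\lambda_{\max}(X)>a+\eps$, we have $\Fn{(I-\Pi)\cR}^2\le n\eps^{-2}$, and hence $\Fn{\Pi\cR}^2\ge n\eps^{-2}$. The probability of this event thus tends to zero.
\end{proof}

To prove part (a) of the proposition, let $a$ be its right side, which we may assume finite. Take a Lipschitz function $\chi:\R\to[0,1]$ that vanishes below $a+\eps$ and equals one above $a+2\eps$. Then $Y=\chi(X)$ is regular and $\|Y\|\le1$.

In $n^{-1}\E\Tr YYX$, replace in turn $X$ by $Z=X^\circ_{\le d}$, the first $Y$ by $Y'=Y^\circ_{\le d'}$, and the second $Y$ by $Y''=Y^\circ_{\le d''}$. The three errors are at most
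\[\|X-Z\|_2,\qquad\|Y-Y'\|_2\|Z\|_2,\qquad\|Y-Y''\|_2\|ZY'\|_2.\]
By Proposition \ref{prop:chain}, \eqref{eq:tail}, and \eqref{eq:product}, they vanish when $n,d'',d',d$ tend to infinity in this order. Applying Lemma \ref{lemma:triple} to each $Z^{(k)}$, we conclude that
\[(a+\eps)\|Y\|_2^2\le n^{-1}\E\Tr Y^2X\le a\|Y\|_2^2+o(1).\]
So $\|Y\|_2\to0$, and Lemma \ref{lemma:outlier} gives $\P[\lambda_{\max}(X)>a+3\eps]\to0$. The same argument applies to $-X$. Since $\E\|X\|^2=O(1)$, part (a) follows.

If part (b) failed, there would be an $L$-regular subsequence with $\|X\|_2\to0$ and $\E\|X\|$ bounded away from zero. This contradicts (a).\qed

\subsection{Proof of Proposition \ref{prop:paths}}

Let $\Sigma_l$ be the $\cV\times\cV$ matrix whose entries are the sums of $W_S$ over self-avoiding paths with $l$ edges. Thus $\Sigma_0=I$ and $\Sigma_1=W$. Let $\Lambda$ be diagonal, equal to $1$ on $[n]$ and to $1/\alpha$ on $[m]$. For $l\ge1$, we claim that
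\[W\Sigma_l=\Sigma_{l+1}+\Lambda\Sigma_{l-1}+E_l,\qquad\E\Fn{E_l}^2=o(n).\]
Attach an edge $vx$ to the start of a path. If $v$ is a new vertex, we obtain a term of $\Sigma_{l+1}$. If the edge retraces the first step, we obtain a path with $l-1$ edges, multiplied by $\sum_xW_{vx}^2=\Lambda_{vv}+o_{L^2}(1)$, where $x$ avoids that path. Otherwise we obtain a graph with $l+1$ distinct edges and $l+1$ vertices. Terms with different edge sets are orthogonal, because the entries of $W$ have symmetric laws. So the last case contributes $O(1)$ to $\E\Fn{E_l}^2$, and the claim follows.

By induction, $P_k$ is within $o(1)$, for $\|\cdot\|_2$, of a fixed polynomial in $\tC$ with degree $k$ and positive leading coefficient. Counting paths gives $(P_k,P_l)\to\mathbf 1\{k=l\}$, so this polynomial is $p_k$. Since $P_k=P_k^{(2k)}$, Proposition \ref{prop:norm}(a) gives $\limsup_n\E\|p_k(\tC)\|\le(2k+1)^{3/2}$. The spectrum of $\tC$ fills $I_\alpha$, which proves the bound on $p_k$.\qed

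\section{Integrals over the orthogonal group}\label{app:haar}

\subsection{Proof of Proposition \ref{prop:deloc}}

Suppose $a$ is odd. Given $\hC$ and $\sigma$, the vector $W^a\sigma$ is uniform on a sphere in $\R^m$ of radius at most $3^a\sqrt n$. The claim is then immediate.

For even $a$, condition on the eigenvalues of $\hC$, with $\|\hC\|\le9$. Adding a constant to $f$ does not change the Gibbs measure, so we may assume $J=f(\hC)\succeq I$. For a fixed polynomial $M$ in $\hC$, put
\[u=M\sigma,\qquad h=J\sigma,\qquad\mathsf e=\sigma^\top h/n,\]
so that $1\le\mathsf e=O(1)$. Let $D_{il}$ be the derivative along $\hC\mapsto e^{sA}\hC e^{-sA}$, where $A=e_ie_l^\top-e_le_i^\top$. Then $D_{il}u=Au-MA\sigma$, which gives
\[\sum_lD_{il}u_l=-nu_i+\sigma_i\Tr M,\qquad\sum_lu_lD_{il}u_i=O(n),\qquad\frac n2D_{il}\mathsf e=\sigma_ih_l-\sigma_lh_i.\]
Orthogonal invariance implies $n^{-2}\sum_{i,l}\E D_{il}\langle\mathsf e\,u_i^3u_l\rangle=0$. Expand the derivative, writing primes for a second replica and $u^3$ for the entrywise cube. We obtain
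\begin{equation}\label{eq:ward}
\E\Big\langle\mathsf e|u|_4^4+\Big(\mathsf e+\frac2n\Big)\frac{u^\top\sigma}n\,\frac{h^\top u^3}n-\mathsf e\,\frac{u^\top\sigma'}n\,\frac{h'^\top u^3}n\Big\rangle=O\big(1+\E\langle|u|_4^3\rangle\big).
\end{equation}

First take $M=J$. The second term is at least $\mathsf e^2|h|_4^4$. Since $|h^\top\sigma'|\le n\sqrt{\mathsf e\mathsf e'}$, the third term is at most $(\sqrt{\mathsf e}\,|h|_4)^3\sqrt{\mathsf e'}\,|h'|_4$ in absolute value. By H\"older's inequality, its average is at most $\langle\mathsf e^2|h|_4^4\rangle$. The second term therefore absorbs the third, and $\E\langle|h|_4^4\rangle=O(1)$.

Now take $M=\hC^{a/2}$. The second and third terms are $O(|u|_4^3(|h|_4+|h'|_4))$. So \eqref{eq:ward} and H\"older's inequality give $\E\langle|u|_4^4\rangle=O(1)$.\qed

\subsection{Proof of Proposition \ref{prop:explicit}}

\noindent{\bf Upper bound.} If $x$ is uniform on the unit sphere and $M\succ0$, then $\E(x^\top Mx)^{-n/2}=(\det M)^{-1/2}$. Use $e^{-y}\le(ey)^{-1}$ and Jensen's inequality. For any bounded $f$ that is negative and bounded away from zero, this gives
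\begin{equation}\label{eq:annealed}
\cF(f)\le\log2-\frac12-\frac12\int\log(-f).
\end{equation}
Put $c=Q_\nu$. Taking $f=-1/(c+\eps)$ in \eqref{eq:rearr} and letting $\eps\to0$ proves the upper bound.

\medskip\noindent{\bf Second moment.} Suppose that $\nu\preceq\MP_1$ has finite support in $(0,\infty)$. The case $\nu=\delta_1$ is immediate, so we exclude it. Let $f_0=-1/c$, and let $J$ be orthogonally invariant with the corresponding eigenvalues. For $u>0$ define
\[A(u)=\frac12\inf_{\theta<1/\max c}\Big\{-\theta u-\int\log\Big(\frac1c-\theta\Big)-1-\log u\Big\},\]
and let $A(0)=A(0+)=0$. We use the spherical integrals of rank one and two \cite{GM}, in the uniform form of \cite[Propositions 2.7--2.9]{FW}. These apply because the law of $f_0$ has an atom at its upper edge. They state that, uniformly over $\sigma,\sigma'\in\{\pm1\}^n$ with $q=\sigma^\top\sigma'/n$,
\[\frac1n\log\E e^{\sigma^\top J\sigma/2}=A(1)+o(1),\qquad\frac1n\log\E e^{(\sigma^\top J\sigma+\sigma'^\top J\sigma')/2}=A(1+q)+A(1-q)+o(1).\]
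Since $\int c=1$, the infimum for $u=1$ is attained at $\theta=0$. So $A(1)=\frac12\int\log c-\frac12$.

For $u\in(0,2]$, choose $\theta=(\sqrt u-1)/u<1/4$. The Cauchy transform of $\MP_1$ gives $\int x(1-\theta x)^{-1}\MP_1(dx)=u$. Differentiating in $u$ then verifies that
\[\theta u+\int\log(1-\theta x)\,\MP_1(dx)=2\sqrt u-2-\log u.\]
The function $\log(1-\theta x)$ is concave, so the left side can only increase when $\MP_1$ is replaced by $\nu$. Therefore $A(u)\le A(1)+1-\sqrt u$ on $[0,2]$.

The fraction of pairs $(\sigma,\sigma')$ with overlap $q$ is at most $e^{-nI(q)}$, where $I(q)=\sum_{k\ge1}q^{2k}/(2k(2k-1))$. The function $2-\sqrt{1+q}-\sqrt{1-q}$ is a series in $q^2$ with nonnegative coefficients. The first is $1/4$, and their sum is $2-\sqrt2<0.59$. Hence, for $|q|\le1$,
\[2-\sqrt{1+q}-\sqrt{1-q}\le\frac{q^2}4+0.34\,q^4\le\frac{q^2}2+\frac{q^4}{12}+\frac{q^6}{30}\le I(q).\]
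The middle inequality holds because $\frac14-0.257x+x^2/30$ is decreasing on $[0,1]$ and positive at $1$. It follows that $\E e^{2\Phi(J)}\le e^{o(n)}(\E e^{\Phi(J)})^2$.

A deviation of $\Phi(J)$ from its mean by $\eps n$ has exponentially small probability \cite[Section 5]{FW}. The Paley--Zygmund inequality thus gives $\cF(f_0)=\log2+A(1)$. That is, \eqref{eq:annealed} is an equality at $f_0$.

\medskip\noindent{\bf Lower bound.} The right side of \eqref{eq:annealed} is differentiable at $f_0$ in every bounded direction, with gradient $c/2$. The convex function $\cF$ lies below it and touches it at $f_0$, so it has the same derivatives there. For all bounded $f$ on $(0,1)$, we deduce that
\[\cF(f)-\frac12\int fc\ \ge\ \cF(f_0)-\frac12\int f_0c=\log2+\frac12\int\log c.\]
For a general $\nu\preceq\MP_1$, apply this to the averages of $Q_\nu$ over the dyadic intervals of a given length. These averages are positive, their law is $\preceq\nu$, and averaging only increases $\int\log c$. Letting the length tend to zero with $f$ fixed proves equality in the proposition. The value at $\MP_1$ follows from $\int\log x\,\MP_1(dx)=-1$.

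\medskip\noindent{\bf The laws $\MP_\alpha$.} For $\alpha>1$, let $\Delta(x)=\int(y-x)_+(\MP_1-\MP_\alpha)(dy)$. Both $\Delta$ and $\Delta'$ vanish at $0$ and $4$. On $(0,4)$, the difference of densities $\Delta''$ has the sign of the convex quadratic
\[x(4-x)-4\alpha+(\alpha x-\alpha-1)^2,\]
which is positive outside $I_\alpha$. So $\Delta$ is strictly convex, then concave, then strictly convex. Hence $\Delta>0$ on $(0,4)$, and $\MP_\alpha\preceq\MP_1$.

For $t$ close to $1$, the law $(\MP_\alpha)_t$ is supported in a fixed compact subinterval of $(0,4)$. On that interval the corresponding function $\Delta$ remains positive. Elsewhere it is nonnegative by Jensen's inequality. Thus $(\MP_\alpha)_t\preceq\MP_1$ for some $t>1$, and $t_*(\MP_\alpha)>1$.\qed

\section{Upper bound for binary data}

For binary data, the Gibbs measure might concentrate near one of the observations. The next proposition shows that this does not raise the free energy of the couplings $-\hC^{-1}$.

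\begin{proposition}\label{prop:upper}
In the setting of Theorem \ref{thm:data}, in probability,
\[-\frac1n\ell(-\hC^{-1})\le\log2+\frac12\int\log x\,\MP_\alpha(dx)+o(1).\]
\end{proposition}
\begin{proof}
Fix $s>0$, put $\hC_s=\hC+sI$, and let $z\sim N(0,I_m/m)$. Given the data, $\sum_az_a\xi^a$ has law $N(0,\hC)$. Evaluate the density of $N(0,\hC_s)$ at each $\sigma$ as a convolution, and average over the data. This gives
\[\E\big[(\det\hC_s)^{-1/2}e^{\Phi(-\hC_s^{-1})}\big]=2^n\,\E[p(z)^n],\qquad p(z)=s^{-1/2}\,\E_\epsilon\,e^{-(1-\epsilon^\top z)^2/2s},\]
where $\epsilon$ is uniform on $\{\pm1\}^m$. For a large constant $R$, the event $\|z\|^2>R$ contributes at most $e^{-n}$ to $\E[p(z)^n]$.

Suppose $\|z\|^2\le R$. Let $B=\{a:|z_a|>n^{-1/4}\}$, so that $|B|\le R\sqrt n$, and let $v=\sum_{a\notin B}z_a^2$. Replacing the signs $\epsilon_a$ with $a\notin B$ by Gaussians changes $p(z)$ by $O(n^{-1/4})$. Next use $-y^2/2w\le w/2-y$ and $\cosh x\le e^{x^2/2}$. We obtain
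\[p(z)\le\frac{\E_\epsilon\,e^{-(1-\epsilon_B^\top z_B)^2/2(v+s)}}{\sqrt{v+s}}+o(1)\le(1+o(1))\,v^{-1/2}\exp\Big(\frac{v+s+\|z_B\|^2}2-1\Big).\]
There are $e^{o(n)}$ possible sets $B$. For a fixed set $B$ of size at most $R\sqrt n$, the variables $v$ and $z_B$ are independent, and $mv$ is chi-squared with $m-|B|$ degrees of freedom. Since $\alpha>1$, direct integration and Stirling's formula give
\[\E e^{n\|z_B\|^2/2}=e^{o(n)},\qquad\E[v^{-n/2}e^{nv/2}]=e^{n/2+o(n)}.\]
Hence $\E[p(z)^n]\le e^{n(s-1)/2+o(n)}$. By Markov's inequality and the monotonicity of $\Phi$, in probability,
\[-\ell(-\hC^{-1})=\Phi(-\hC^{-1})+\frac n2\le\Phi(-\hC_s^{-1})+\frac n2\le n\log2+\frac{ns}2+\frac12\log\det\hC_s+o(n).\]
Let $n\to\infty$ and then $s\to0$.
\end{proof}

\end{document}
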